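\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm,amsmath,enumerate,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\numberwithin{equation}{section}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Hess}{Hess}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\e}{\varepsilon}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fz}{\mathfrak{z}}

\title{Ricci-Positive Metrics on Connected Sums of Symmetric Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Perelman and Burdick proved that connected sums of compact simply connected symmetric spaces of rank one carry metrics of positive Ricci curvature. We remove the restriction on the rank. The same method gives an invariant Ricci-positive metric on every closed simply connected manifold with a cohomogeneity two action of a compact connected semisimple group. We also exhibit an obstruction. It shows that the last statement fails in cohomogeneity three, and that the connected sum of two simply connected Ricci-positive orbifolds need not be Ricci-positive.

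\noindent MSC classes: 53C20, 53C35, 57S15.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Background and Main Results}

It is not known whether the connected sum of two closed simply connected manifolds of positive Ricci curvature again admits such a metric. After the examples of Cheeger \cite{Ch} and Sha and Yang \cite{SY}, Perelman \cite{Pe} treated arbitrary sums of complex projective planes. Burdick isolated the property of the summands that his argument needs. A \emph{core metric} for a closed manifold $M^n$ is a Ricci-positive metric on $M^n\setminus D^n$ whose boundary is round and strictly convex.

\begin{theorem}\cite[Theorem B]{Bu1}\label{sum}
If $n\ge4$ and $M_1^n,\dots,M_k^n$ have core metrics, then $M_1\#\cdots\#M_k$ admits a metric of positive Ricci curvature.
\end{theorem}

Burdick found core metrics for the simply connected compact symmetric spaces of rank one \cite{Bu1}. Reiser \cite{Re} showed that products, linear sphere bundles and projective bundles inherit them, and constructed one for $SU(3)/SO(3)$. These constructions begin with a fiber bundle or with a decomposition into two disk bundles. We need neither.

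\begin{mainthm}\label{A}
Every compact simply connected symmetric space has a core metric.
\end{mainthm}

\begin{mainthm}\label{B}
Any finite connected sum of compact simply connected symmetric spaces of the same dimension $n\ge 4$ admits a metric of positive Ricci curvature.
\end{mainthm}

The summands in Theorem \ref{B} may be oriented arbitrarily. They include all compact simply connected Lie groups, all simply connected Grassmannians, and all exceptional spaces. They may also be mixed with any other manifolds that have core metrics.

The proof uses the isotropy action. We shrink its orbits by a Cheeger deformation whose parameter varies from orbit to orbit. In the limit the Ricci tensor becomes a weighted Ricci tensor on the orbit space, and we are free to choose the weight. The main point (Theorem \ref{lift}) is that the weight need not satisfy any boundary condition. As the orbits shrink, positive curvature concentrates along the singular orbits, and it absorbs whatever corner the weight has there. In a simply connected symmetric space the cut locus of the base point consists of singular orbits, so the weight may keep decreasing all the way to the cut locus. This pays for opening the base point into a convex boundary.

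Theorem \ref{lift} also bears on the existence of invariant metrics. Grove and Ziller \cite{GZ} proved that a closed cohomogeneity one manifold with finite fundamental group has an invariant Ricci-positive metric. The K3 surface shows that this fails in cohomogeneity four, which left open the cases of cohomogeneity two and three; see \cite{BW} for partial results. Bazaikin and Matvienko \cite{BM} treated $T^2$-actions on four-manifolds. Searle and Wilhelm \cite{SW} treated actions whose principal orbits have finite fundamental group and whose orbit space is itself Ricci-positive. In cohomogeneity two the latter condition allows the orbit space at most three corners. We allow any number.

\begin{mainthm}\label{C}
Let a compact connected Lie group $G$ act with cohomogeneity two on a closed simply connected manifold $M$. If the principal orbits have finite fundamental group, for instance if $G$ is semisimple, then $M$ admits a $G$-invariant metric of positive Ricci curvature.
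\end{mainthm}

In cohomogeneity three the answer is negative. The obstruction responsible for this also settles the connected sum question for orbifolds.

\begin{mainthm}\label{D}
\leavevmode
\begin{enumerate}[(i)]
\item There are a smooth circle action on $S^4$ and a smooth $SU(2)$-action on a closed simply connected six-manifold, both of cohomogeneity three, that preserve no metric of positive Ricci curvature.
\item For every $n\ge4$ there is a closed Ricci-positive $n$-orbifold $\mathcal O$ with trivial orbifold fundamental group such that $\mathcal O\#\mathcal O$ has no Ricci-positive orbifold metric.
\end{enumerate}
\end{mainthm}

We do not settle the connected sum question for arbitrary manifolds, nor the case of cohomogeneity two when the principal orbits have infinite fundamental group.

Several ingredients are borrowed. Combining a Cheeger deformation with a conformal change near the singular orbits is the method of \cite{SW}, where the weight is constant. The passage between collapsed fibers and weighted Ricci curvature is due to Lott \cite{Lo}; it was applied to weighted connected sums in \cite{RT}. Our power-law profiles are related to those of Nabonnand \cite{Na} and Pan and Wei \cite{PW}. Correcting the length of a flat circle direction by a superharmonic function is familiar from \cite{GPT}. Double branched covers of orbit spaces were used by Grove and Wilking \cite{GW} for nonnegative sectional curvature.

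Section \ref{deform} proves the lifting theorem. Theorems \ref{A} and \ref{B} are proved in Section \ref{core}, Theorem \ref{C} in Section \ref{two}, and Theorem \ref{D} in Section \ref{obstruction}.

\subsection{Notation}

A boundary is convex if its second fundamental form with respect to the outward normal is positive definite. If $G$ acts on $M$, then $Z^*$ is the action field of $Z\in\fg$, and $\fg_p$ is the isotropy algebra at $p$. An orbit is singular if its dimension is less than that of a principal orbit. We write $S$ for the union of the singular orbits, $M_0=M\setminus S$, and $Q_0=M_0/G$. An invariant metric makes $Q_0$ a Riemannian orbifold.

We will patch invariant metrics by applying an invariant partition of unity to their duals on $T^*M$. If the local metrics induce the same metric on $Q_0$, so does the result. If they have the same normal spaces to the orbits, so does the result.

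\section{Warped Cheeger Deformations}\label{deform}

In this section a compact connected Lie group $G$ acts isometrically on a closed connected manifold $(M,g)$ with cohomogeneity at least two. Fix a bi-invariant inner product $\langle\,,\rangle_0$ on $\fg$ and a principal isotropy algebra $\fh$. Let $\fz$ be the space of central elements orthogonal to $\fh$, and put
$$\fg'=\fz^\perp,\qquad q=\dim\fg'-\dim\fh .$$
The principal orbits have finite fundamental group exactly when $\fz=0$. For a positive function $h$ on $Q_0$, set
$$\Ric^h=\Ric_{Q_0}-q\,\frac{\Hess h}{h},\qquad Lu=\Delta_{Q_0}u+q\langle\nabla u,\nabla\log h\rangle .$$

\subsection{Polar Tubes and the Lifting Theorem}

A tube about an orbit $G/K$ is an equivariant open embedding of $G\times_KB$, where $B$ is a ball in the slice representation $V$. We call the tube \emph{polar} if the identity component of $K$ acts polarly on $V$, with section $\fa$, and $\fa\cap B$ meets the orbits $g$-orthogonally.

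We recall the structure of polar representations \cite{Da,PT}. Choose a unit normal $\alpha$ for each wall in $\fa$, and regard it also as a linear form. There is an orthogonal splitting $V=\fa\oplus\bigoplus_\alpha V_\alpha$ such that
$$Z\cdot x=\sum_\alpha\alpha(x)Z_\alpha\qquad(Z\in\fk,\ x\in\fa),$$
where $Z_\alpha\in V_\alpha$ depends linearly on $Z$. The subalgebra $\fk_\alpha$ annihilating $\ker\alpha$ generates a transitive action on the unit sphere of $\R\alpha\oplus V_\alpha$, and $V_\alpha\neq0$. In particular every vector of $V_\alpha$ equals $Z_\alpha$ for some $Z\in\fk_\alpha$. Smooth Weyl-invariant functions on $\fa$ extend to smooth invariant functions on $V$.

By invariance it suffices to compute at points $x\in\fa$ off the walls, in the chart $(W,y)\mapsto[\exp W,y]$ on $\fk^\perp\oplus V$. We write $X_\fa$ and $X_\alpha$ for the components of a tangent vector $X$ in this chart. The action of $\fk$ is linear in the chart. Hence, for $Z\in\fk$ and an invariant function $u$,
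\begin{align}
\nabla_XZ^*&=Z\cdot X+O(|Z^*||X|),\label{killing}\\
\Hess u(X,Y)&=D^2u(X_\fa,Y_\fa)+\sum_\alpha\frac{\partial_\alpha u}{\alpha(x)}\langle X_\alpha,Y_\alpha\rangle+O(|du||X||Y|).\label{hess}
\end{align}
The errors involve only the Christoffel symbols of $g$. The coefficient $\partial_\alpha u/\alpha(x)$ is the average of $D^2u(\alpha,\alpha)$ over the segment from $x$ to its mirror image in $\ker\alpha$.

Suppose that $S$ is covered by finitely many polar tubes, which we fix and shrink slightly. A continuous invariant function is \emph{piecewise smooth} if it is smooth on $M_0$ and, in each of these tubes, smooth on every closed Weyl chamber.

\begin{theorem}\label{lift}
Suppose that $S$ is covered by polar tubes, and that $h>0$ is piecewise smooth with $\Ric^h\ge c>0$ on $Q_0$. Assume one of the following.
\begin{enumerate}[(i)]
\item $\fz=0$.
\item $\dim\fz=1$, and there is a piecewise smooth $\varphi$ with $L\varphi\le-1$ on $Q_0$ that is smooth outside a closed invariant set $S'\subset S$. Moreover, $\fg_p$ is not orthogonal to $\fz$ for any $p\in S'$.
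\end{enumerate}
Then $M$ admits a $G$-invariant metric of positive Ricci curvature.

Suppose in addition that $\iota$ is an isometric involution that commutes with $G$ and preserves $h$ and $\varphi$. Assume that its fixed set is a hypersurface $\Sigma$ of positive sectional curvature, and that $h$ and $\varphi$ are smooth near $\Sigma$ and constant on $\Sigma$. Then the new metric can be chosen $\iota$-invariant, with its restriction to $\Sigma$ joined to $g|_\Sigma$ through metrics of positive sectional curvature.
\end{theorem}

\subsection{Auxiliary Functions}

\begin{lemma}\label{bump}
Given $\eta,\Lambda>0$, there are a smooth invariant function $\psi$ and an invariant neighborhood $\mathcal U$ of $S$ with the following properties. We have $\|\psi\|_{C^1}\le\eta$ and $\Hess\psi\le\eta g$ on $M$. At each principal point of $\mathcal U$ there is a unit covector $\theta$, vanishing on the orbit, with $\Hess\psi\le\eta g-\Lambda\theta^2$.
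\end{lemma}

\begin{proof}
Choose an even function $\zeta$ on $\R$ with $|\zeta|,|\zeta'|\le\eta'$ and $\zeta''\ge-\eta'$, and with $\zeta''\ge\Lambda'$ near $0$. In each tube take the invariant extension of $-\sum_\alpha\zeta(\alpha(x))$. By \eqref{hess}, its Hessian is at most $C\eta'g$ everywhere, and at most $C\eta'g-\Lambda'\alpha(X_\fa)^2$ near the wall $\ker\alpha$. Patch these functions, and the zero function away from $S$, with a fixed invariant partition of unity. This adds errors of size $O(\eta')$. Now take $\eta'$ small and $\Lambda'$ large.
\end{proof}

Let $u$ be piecewise smooth. In each tube convolve $u|_\fa$ with a radial mollifier supported in the ball of radius $\e$. Extend the results invariantly and patch them with $u$ by a fixed partition of unity. Call the result $u_\e$. It has uniformly bounded gradient, and $u_\e\to u$ in $C^2$ on compact subsets of $M_0$.

Only the normal derivative of $u|_\fa$ jumps across a wall. Thus \eqref{hess} shows that the Hessian of each local piece is bounded by
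\begin{equation}\label{moll}
C|X||Y|+C\sum_\alpha\frac{|X_\alpha||Y|}{\e+|\alpha(x)|}+\frac C\e\sum_{|\alpha(x)|\le\e}|\alpha(X_\fa)||Y| .
\end{equation}
In particular $|\Hess u_\e|\le C/\e$.

\subsection{The Curvature of the Deformation}

Fix a smooth invariant function $u$, and put $h_1=h_\e$ and $h_2=1+\e^2u$. Give $M\times G$ the metric
$$g+\e^2\left(h_1^2\,\langle\,,\rangle_0|_{\fg'}+h_2^2\,\langle\,,\rangle_0|_{\fz}\right).$$
The diagonal left action of $G$ is free and isometric. Its quotient is $M$, with a $G$-invariant metric $g_\e$.

We work over principal points $p$, at $(p,1)$. Unadorned norms and inner products refer to $M\times G$, so that $|Z|$ is comparable to $\e|Z|_0$ for $Z\in\fg$. We write $Z=Z_1+Z_2$ according to $\fg=\fg'\oplus\fz$. The vertical vectors are $\bar Z=(Z^*,Z)$. A vector $v=(X,U)$ is horizontal if and only if
\begin{equation}\label{hor}
g(X,Z^*)+\langle U,Z\rangle=0\qquad\text{for all }Z\in\fg .
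\end{equation}
Every $X$ occurs in exactly one horizontal vector.

For $e=(E,F)$, the curvature of the multiply warped product $M\times G$ is
\begin{equation}\label{curv}
\begin{split}
R(v,e,e,v)={}&R^g(X,E,E,X)+\tfrac14|[U,F]|^2\\
&-\sum_i\frac1{h_i}\Big(\Hess h_i(X,X)|F_i|^2+\Hess h_i(E,E)|U_i|^2-2\Hess h_i(X,E)\langle U_i,F_i\rangle\Big)\\
&-\sum_{i,j}\langle\nabla\log h_i,\nabla\log h_j\rangle\Big(|U_i|^2|F_j|^2-\langle U_i,F_i\rangle\langle U_j,F_j\rangle\Big).
\end{split}
\end{equation}
For horizontal $v$ and $e$, the O'Neill tensor satisfies $\langle A_ve,\bar Z\rangle=-\langle\nabla_v\bar Z,e\rangle$. Therefore
\begin{equation}\label{oneill}
\langle A_ve,\bar Z\rangle=-g(\nabla_XZ^*,E)\pm\tfrac12\langle Z,[U,F]\rangle-\sum_i\Big(X(\log h_i)\langle Z_i,F_i\rangle-E(\log h_i)\langle Z_i,U_i\rangle\Big).
\end{equation}
Below, $\sum_e$ denotes the sum over an orthonormal basis of horizontal vectors. O'Neill's formula reads
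$$\Ric_{g_\e}(v,v)=\sum_e\left(R(v,e,e,v)+3|A_ve|^2\right).$$
We collect its nonnegative terms in
$$T=\sum_e\left(\tfrac14|[U,F]|^2+3|A_ve|^2\right),\qquad\text{and put}\quad\Theta^2=T+|X|^2 .$$

In the next two lemmas, the constants are uniform over metrics conformal to $g$ by a factor with bounded $C^1$-norm. They are also independent of $u$, provided that $\e$ is small enough in terms of $u$.

\begin{lemma}\label{key}
Every horizontal vector $v=(X,U)$ satisfies
$$|U|\le C\e^{-1}|X|,\qquad|U_1|\le C\e\Theta,\qquad|\Hess h_\e(X,\cdot)|\le C\Theta .$$
\end{lemma}

\begin{proof}
The first estimate is \eqref{hor} with $Z=U$. For the others put $\Theta_1^2=\Theta^2+|U_1|^2$. By \eqref{oneill}, every horizontal $e=(E,F)$ and every $Z\in\fg$ satisfy
\begin{equation}\label{test}
|g(\nabla_XZ^*,E)|\le C\left(|Z^*|+\e|Z|_0\right)\Theta_1|e| .
\end{equation}

\emph{The Hessian.} Work in a polar tube, and put $d_\alpha=\e+|\alpha(x)|$. Given a unit vector $Y\in V_\alpha$, choose $Z\in\fk_\alpha$ with $Z_\alpha=Y$ and $|Z|_0\le C$. Then $|Z^*|\le Cd_\alpha$.

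First let $E$ be $g$-dual to the covector $X\mapsto\alpha(X_\fa)$. This covector vanishes on the orbit, so $(E,0)$ is horizontal. Since $\alpha((Z\cdot X)_\fa)=-\langle Y,X_\alpha\rangle$, equations \eqref{killing} and \eqref{test} give
$$|X_\alpha|\le Cd_\alpha\Theta_1 .$$
Next suppose that $|\alpha(x)|\le\e$, and let $E$ be dual to $X\mapsto\langle Y,X_\alpha\rangle$. This covector is $O(\e)$ on the action fields of unit vectors of $(\fg,|\cdot|_0)$. So the horizontal vector $(E,F)$ has bounded norm. Since $\langle Y,Z\cdot X\rangle=\alpha(X_\fa)+O(|X_\alpha|)$, we obtain
$$|\alpha(X_\fa)|\le C\e\Theta_1 .$$
With \eqref{moll}, these two bounds give $|\Hess h_\e(X,\cdot)|\le C\Theta_1$.

\emph{The component $U_1$.} Let $\fa_1$ be the intersection of the walls with $|\alpha(x)|\le\e$, or $\fa$ if there are none. Let $\fk_1\subset\fk$ be the subalgebra annihilating $\fa_1$, and let $\fm$ be its orthogonal complement in $\fg$. Outside the tubes take $\fk_1=\fg_p$. Only finitely many $\fk_1$ occur, up to conjugacy. Put $\hat U=h_1^2U_1+h_2^2U_2$, so that $\langle U,Z\rangle=\e^2\langle\hat U,Z\rangle_0$.

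Let $w$ be the component of $x$ orthogonal to $\fa_1$. Then $|w|\le C\e$, and $(w,0)$ is horizontal because the tube is polar. For $Z\in\fk_1$ with $|Z|_0=1$, we have $Z^*=Z\cdot w=\nabla_wZ^*+O(\e^2)$. Since $\nabla Z^*$ is skew, \eqref{hor} and \eqref{test} yield
$$\e^2|\langle\hat U,Z\rangle_0|=|g(X,Z^*)|\le|g(\nabla_XZ^*,w)|+C\e^2|X|\le C\e^2\Theta_1 .$$
Outside the tubes the left side is zero. So the $\fk_1$-component of $\hat U$ has $|\cdot|_0$-norm at most $C\Theta_1$.

Every $\alpha$ that does not vanish on $\fa_1$ has $|\alpha(x)|>\e$. Hence $|Z^*|\ge\e|Z_\fm|_0/C$ for all $Z\in\fg$. Given $W\in\fm$ with $|W|_0=1$, we can therefore find $E$ with $|E|\le C\e$ and $g(E,Z^*)=-\e^2\langle W,Z\rangle_0$ for all $Z$. The horizontal vector $(E,F)$ then has $\hat F=W$ and norm at most $C\e$. The definition of $T$ gives $|[\hat U,W]|_0\le CT^{1/2}$.

Suppose that an element $Y\in\fm$ commutes with $\fm$. For $Z\in\fk_1$ the bracket $[Y,Z]$ lies in $\fm$, and it is orthogonal to $\fm$ by invariance. So $Y$ is central. Since $\fg_p\subset\fk_1$, it follows that $Y\in\fz$. By linear algebra, the $\fg'$-component of $\hat U$ is thus bounded by its $\fk_1$-component together with its brackets with $\fm$. This proves $|U_1|\le C\e\Theta_1$.

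For small $\e$ we conclude that $\Theta_1\le2\Theta$, and the lemma follows.
\end{proof}

For a smooth invariant function $u$ define
$$\mathcal L_\e u=\sum_e\left(\Hess u(E,E)+\langle\nabla u,\nabla\log h_\e\rangle|F_1|^2\right).$$

\begin{lemma}\label{ricci}
There is a constant $C_0$ such that, for small $\e$,
$$\Ric_{g_\e}(v,v)\ge\tfrac12T-C_0|X|^2+\sum_eR^g(X,E,E,X)-\e^2(\mathcal L_\e u)|U_2|^2 .$$
\end{lemma}

\begin{proof}
By Lemma \ref{key}, the terms of \eqref{curv} that involve derivatives of $h_1$ only are bounded by
$$C\left(|X|\Theta+\e^{-1}|U_1|^2+\Theta|U_1|\right)\le C|X|\Theta+C\e\Theta^2 .$$
The terms that involve derivatives of $h_2$ sum to $-\e^2(\mathcal L_\e u)|U_2|^2$, up to an error
$$O\left(\e^2(|X|^2+|X||U|+|U_1||U|)+\e^4|U|^2\right)=O(\e\Theta^2),$$
whose constant depends on $u$. Finally, $C|X|\Theta\le\frac14\Theta^2+C^2|X|^2$.
\end{proof}

\subsection{Proof of the Lifting Theorem}

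\begin{proof}[Proof of Theorem \ref{lift}]
\emph{Step 1. Near the singular orbits.} Take $\psi$ and $\mathcal U$ from Lemma \ref{bump} with $\eta\le1$, and replace $g$ by $e^{2\psi}g$. Up to the conformal factor, this adds to $R^g$ the Kulkarni--Nomizu product of $g$ with
$$B=-\Hess\psi+d\psi^2-\tfrac12|d\psi|^2g .$$
We have $B\ge-2\eta g$ on $M$, and $B\ge-2\eta g+\Lambda\theta^2$ on $\mathcal U$. If $\eta$ is small, then $\Ric^h\ge c/2$ and $L\varphi\le-1/2$ for the new metric, whatever $\Lambda$ is.

The term $\theta^2$ contributes $|\theta(X)E-\theta(E)X|^2$ to $R^g(X,E,E,X)$. Since the cohomogeneity is at least two, there are two orthogonal horizontal vectors of the form $(E,0)$, one of them dual to $\theta$. Together they contribute at least $|X|^2/C$, and the other basis vectors contribute nonnegatively. Hence $\sum_eR^g(X,E,E,X)\ge(\Lambda/C-C)|X|^2$ on $\mathcal U$. The constant $C_0$ does not depend on $\Lambda$. So we may fix $\Lambda$ such that
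\begin{equation}\label{near}
\Ric_{g_\e}(v,v)\ge\tfrac12T+|X|^2-\e^2(\mathcal L_\e u)|U_2|^2\qquad\text{on }\mathcal U .
\end{equation}
From now on constants may depend on $\psi$.

\emph{Step 2. Away from the singular orbits.} Work on a compact subset of $M_0$. Split $v=v'+v''$, where $v'=(X',0)$ with $X'$ normal to the orbit, and $v''=(X'',U)$ with $X''$ tangent to it. By \eqref{hor}, $|X''|\le C\e|U|$. Choose the basis vectors $e$ to be of these two types. Then $\sum_e|F_1|^2\to q$ as $\e\to0$. In particular $\mathcal L_\e u\to Lu$ uniformly.

For $Z\in\fg_p$, the endomorphism $\nabla Z^*$ annihilates the normal space of the orbit, and $\langle Z,F\rangle=0$. So \eqref{oneill} gives $\langle A_{v'}e,\bar Z\rangle=0$. For $Z\perp\fg_p$ we have $|\bar Z|\ge|Z|_0/C$, and \eqref{oneill} gives two further facts. First, $A_{v'}$ converges to the O'Neill tensor of $M_0\to Q_0$ on vectors $e$ of the first type, and to zero on those of the second. Second, the components of $A_{v''}e$ along these $\bar Z$ are $O(|X''|+|U_1|+\e|U|)$. Together with \eqref{curv} and its polarization, we obtain
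\begin{gather*}
\Ric_{g_\e}(v',v')=\Ric^h(X',X')+o(1)|X'|^2,\\
|\Ric_{g_\e}(v',v'')|\le C|X'|\left(|U_1|+\e|U|\right).
\end{gather*}
Apply Lemmas \ref{key} and \ref{ricci} to $v''$, and absorb the mixed term. This gives constants $c_1,C_1>0$, independent of $u$, such that for small $\e$
\begin{equation}\label{far}
\Ric_{g_\e}(v,v)\ge c_1|X'|^2+c_1\e^{-2}|U_1|^2-\e^2\left(C_1+\mathcal L_\e u\right)|U_2|^2\qquad\text{on }M\setminus\mathcal U .
\end{equation}

If $\fz=0$, then \eqref{near} and \eqref{far} bound $\Ric_{g_\e}$ below by a positive constant on the principal part, and hence on all of $M$.

\emph{Step 3. The flat direction.} In case (ii) put $N=8(C_1+1)$. Let $\varphi_\delta$ be the smoothing of $\varphi$ at a small scale $\delta$. Outside a $C\delta$-neighborhood $\mathcal V\subset\mathcal U$ of $S'$, it is $C^2$-close to $\varphi$ along the sections. So $L\varphi_\delta\le-1/4$ on $M_0\setminus\mathcal V$, and $L\varphi_\delta\le C/\delta$ on all of $M_0$.

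At a point of $\mathcal V$, choose a unit vector $Z$ in the isotropy algebra of a nearby point of $S'$, with $|Z_2|_0\ge1/C$. This is possible because there are finitely many orbit types. Then $|Z^*|\le C\delta$. By \eqref{hor} and Lemma \ref{key},
\begin{equation}\label{sink}
\e|U_2|\le C\delta|X|+C\e^2\Theta\qquad\text{on }\mathcal V .
\end{equation}
Fix $\delta$ small in terms of $N$.

Now put $u=N\varphi_\delta+\psi'$, where $\psi'$ and $\mathcal U'\subset\mathcal U$ come from Lemma \ref{bump} with constants $\eta'$ and $\Lambda'$. We have $\mathcal L_\e\psi'\le C\eta'$ everywhere, and $\mathcal L_\e\psi'\le C\eta'-\Lambda'$ on $\mathcal U'$. Choose $\eta'$ small, then $\Lambda'$ large, then $\e$ small. Since $\mathcal L_\e\to L$ on $M\setminus\mathcal U'$, we can arrange that
$$\mathcal L_\e u\le-(C_1+1)\ \text{ on }M\setminus\mathcal V,\qquad\mathcal L_\e u\le CN/\delta\ \text{ on }\mathcal V .$$
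On $\mathcal V$, inequality \eqref{sink} bounds the last term of \eqref{near} by $CN\delta|X|^2+o(1)\Theta^2$, which is at most $\frac12|X|^2+\frac14T$. Thus \eqref{near} and \eqref{far} again give a positive lower bound for $\Ric_{g_\e}$.

\emph{Step 4. The involution.} Do not mollify $h$ or $\varphi$ near $\Sigma$, and average all auxiliary functions over $\iota$. The estimates above are unaffected. The metric induced on $\Sigma$ is the same deformation applied to $e^{2\psi}g|_\Sigma$, with $h_1$ constant and $u=\mathrm{const}+\psi'$.

Since $\Sigma$ is totally geodesic, the upper bounds on the Hessians of $\psi$ and $\psi'$ pass to $\Sigma$. So for small $\eta$ the metrics $e^{2s\psi}g|_\Sigma$, $0\le s\le1$, have sectional curvature at least some $c_2>0$. Regard $U_2$ and $F_2$ as real numbers. Then \eqref{curv} gives, on $\Sigma\times G$,
$$R(v,e,e,v)\ge c_2|X\wedge E|^2-2\e^2\eta'|F_2X-U_2E|^2 .$$
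On horizontal vectors, $U_2$ is a linear function of $X$ of norm at most $C/\e$. Hence $\e|F_2X-U_2E|\le C|X\wedge E|$. For small $\eta'$ the quotient therefore has positive sectional curvature, and keeps it when $\psi'$ is scaled to zero. What remains is an ordinary Cheeger deformation of a positively curved metric. Undo it, and then scale $\psi$ to zero.
\end{proof}

\section{Construction of the Core}\label{core}

\subsection{The Orbit Space}\label{alcove}

Let $M^n$ be an irreducible compact simply connected symmetric space of rank $r\ge2$. Let $G$ be the identity component of the isotropy group of a point $o$. We use the following standard facts \cite[Chapters VII and VIII]{He}.

The action of $G$ is polar, with flat sections. The orbit space is the alcove
$$\mathcal A=\{x:\gamma(x)\le\pi\}$$
in a closed Weyl chamber of $\R^r$, where $\gamma$ is the highest restricted root. The singular orbits are those over $\partial\mathcal A$. The cut locus of $o$ is the set $S'$ of orbits over the facet $\gamma=\pi$, and the injectivity radius is $R=\pi/|\gamma|$.

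Every Weyl conjugate $\beta$ of $\gamma$ has $|\beta|\le\pi$ on $\mathcal A$. By irreducibility, the mean of $\beta(x)^2$ over these conjugates is $|\gamma|^2|x|^2/r$. Hence
\begin{equation}\label{radius}
|x|\le\sqrt r\,R\qquad\text{on }\mathcal A .
\end{equation}

There are at least $r(r+1)/2$ positive restricted roots, and the dimension of a principal orbit is the sum of their multiplicities. If $\fz\ne0$, then $M$ is Hermitian and $\dim\fz=1$. The root system is then $C_r$ or $BC_r$, so it has at least $r^2$ positive roots. In all cases
\begin{equation}\label{qbound}
q\ge r(r+1)/2 .
\end{equation}
In the Hermitian case the center of $\fg$ is spanned by the complex structure. By the polysphere theorem, this element has a nonzero component in the root space of $\gamma$. That root space lies in the isotropy algebra along the facet $\gamma=\pi$. So when $\fz\neq0$, no isotropy algebra on $S'$ is orthogonal to $\fz$.

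\subsection{The Form of the Metric}

Let $\Omega\subset S^{r-1}$ be the spherical Weyl chamber. We now replace the vertex of the flat cone over $\Omega$ by a neck.

\begin{lemma}\label{neck}
If $q\ge r(r+1)/2$, then there are numbers $0<t_1<t_2$ and positive smooth functions $f(t)$ on $[0,t_2]$ and $h$ on $[0,t_2]\times\Omega$ with the following properties.
\begin{enumerate}[(i)]
\item Near $t=0$, both $f$ and $h$ are even functions of $t$ alone.
\item For $t\ge t_1$ we have $f'=1$, and $h$ depends only on $t$. Moreover $f(t_1)<R$ and $f(t_2)=\sqrt r\,R$.
\item The metric $dt^2+f^2g_\Omega$ has $\Ric^h>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $d=r-1$. For the moment let $h$ depend only on $t$, and write
$$\kappa=f'/f,\qquad\omega=h'/h,\qquad\sigma=d\kappa+q\omega .$$
The radial and tangential eigenvalues of $\Ric^h$ are
\begin{equation}\label{eigen}
-\sigma'-d\kappa^2-q\omega^2\qquad\text{and}\qquad(d-1)f^{-2}-\kappa'-\kappa\sigma .
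\end{equation}

\emph{The exponents.} We claim that there are $a,b>0$ with
\begin{equation}\label{exponents}
qb-da>1,\qquad qb-da>qb^2+da^2,\qquad1+a/b>\sqrt r .
\end{equation}
Put $s=\sqrt r-1$, so that $s\le r/4$ and $s^2\le d$. For $q=r(r+1)/2$ we have $q-ds\ge r(r+3)/4$, and so
$$(q-ds)^2\ge\tfrac{25}{16}r^2>\tfrac32r^2>q+d^2\ge q+ds^2 .$$
The inequality $(q-ds)^2>q+ds^2$ persists for larger $q$, and also when $s$ is increased slightly. With such an $s$, choose $b$ strictly between $1/(q-ds)$ and $(q-ds)/(q+ds^2)$, and put $a=sb$. This proves the claim.

\emph{The expanding part.} Consider the two profiles
$$\kappa=\sigma=-t\qquad\text{and}\qquad\kappa=\frac a{1-t},\quad\omega=-\frac b{1-t}.$$
The first makes both expressions in \eqref{eigen} positive for $|t|\le2\delta$, if $\delta$ is small. The second does so for $0\le t<1$, by \eqref{exponents}. Both statements hold without the term $(d-1)f^{-2}$.

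Pass from the first profile to the second on $[\delta,2\delta]$, by a convex combination of the pairs $(\kappa,\omega)$ with an increasing cutoff. The second profile has the smaller $\sigma$, and $-d\kappa^2-q\omega^2$ is concave. So the radial eigenvalue stays positive. Integrate to get functions $f_0$ and $h_0$ on $[0,1)$.

The tangential eigenvalue may be negative on $[\delta,2\delta]$. To correct this, choose a linear function $\rho$ that is positive on $\Omega$. Choose also a cutoff $\chi\ge0$, supported in $(0,3\delta)$ and equal to $1$ on $[\delta,2\delta]$. Put
$$f=\lambda f_0,\qquad h=h_0\left(1+\lambda^2K\chi\rho\right).$$
Since $\Hess\rho=-\rho g_\Omega$, the new factor adds $qK\chi\rho/f_0^2$ to the tangential eigenvalue. All its other contributions to $\Ric^h$ are $O(\lambda)$. Choose $K$ large and then $\lambda$ small. Then $\Ric^h>0$ on $[0,1)\times\Omega$, and $f'<1$ on $[0,3\delta]$.

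\emph{The flat part.} Since $f'\to\infty$ as $t\to1$, there is a first time $t_*>3\delta$ at which $f'=1$. At that time $\omega=-b/(af)$. Continue $f$ linearly, so that the metric becomes a flat cone. The tangent line to $h$ at $t_*$ stays positive until $f=(1+a/b)f(t_*)$. By \eqref{exponents}, we can continue $h$ as a positive decreasing $C^1$ function, with $h''<0$, to a point where $f>\sqrt r\,f(t_*)$. On this part $\Ric^h=-q\Hess h/h>0$.

The eigenvalues of $\Ric^h$ are affine in $f''$ and $h''$. So we may mollify $f$ and $h$ near $t_*$ with an even kernel, which keeps $f$ linear afterward. Finally, rescale the metric so that $f(t_*)$ is slightly less than $R$, and take $t_1$ slightly larger than $t_*$.
\end{proof}

\subsection{Ricci Curvature of the Cores}

We need one further result of Burdick.

\begin{theorem}\cite[Theorem C]{Bu2}\label{isotopy}
Let $X$ be compact and Ricci-positive with convex boundary. Suppose that the boundary metric is joined to $g_1$ through Ricci-positive metrics. Then $X$ has a Ricci-positive metric with convex boundary isometric to $g_1$.
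\end{theorem}

\begin{proof}[Proof of Theorem \ref{A}]
First let $M$ be irreducible of rank at least two. By \eqref{qbound}, Lemma \ref{neck} applies.

Remove from $M$ the ball about $o$ of radius $f(t_1)$, and attach the cylinder $[0,t_1]\times S^{n-1}$, on which $G$ acts through the isotropy representation. The result is diffeomorphic to $M\setminus D^n$. Extend $t$ over it by requiring $f(t)$ to be the distance from $o$. By \eqref{radius}, $t\le t_2$ everywhere.

On the shell $f(t_1)<f(t)<R$, the symmetric metric and the metric $dt^2+f^2ds_{n-1}^2$ have the same sections and the same flat quotient. Patch them there. Then double along $\Sigma=\{t=0\}$, and let $\iota$ be the reflection. We obtain a polar metric $g$ on a closed manifold, whose quotient metric is that of Lemma \ref{neck} on each half. Its normal exponential tubes are polar. The function $h$ is piecewise smooth, and $\Ric^h$ has a positive lower bound.

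If $\fz\ne0$, put $\varphi=-\cosh(\ell t)$. This function is piecewise smooth, and it is smooth away from the two copies of $S'$. The function $Lt$ is bounded, so
$$L\varphi=-\ell^2\cosh(\ell t)-\ell\sinh(\ell t)\,Lt\le-1$$
for large $\ell$. By Section \ref{alcove}, hypothesis (ii) of Theorem \ref{lift} holds.

The hypersurface $\Sigma$ is round, and near it $h$ and $\varphi$ are smooth functions of $t$. Theorem \ref{lift} therefore gives a Ricci-positive metric on $M\setminus D^n$ with totally geodesic boundary. Its boundary metric is joined to a round metric through positively curved ones. A small conformal change, equal to $1$ on the boundary, makes the boundary convex. Theorem \ref{isotopy} then produces a core metric.

Spaces of rank one have core metrics by \cite{Bu1}. A general compact simply connected symmetric space is a product of irreducible ones. By \cite[Theorems A and B]{Re}, if $B$ and $F$ have core metrics, then so does $B\times F$, provided that $\dim B\ge3$ and $\dim F\geq 2$, or that $F=S^2$. This covers all products.
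\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Combine Theorem \ref{A} with Theorem \ref{sum}.
\end{proof}

\section{Manifolds of Cohomogeneity Two}\label{two}

\subsection{Weighted Polygons}

A polygon with geodesic sides and many acute corners must contain a large amount of negative curvature. A weight can compensate for all of it.

\begin{lemma}\label{polygon}
Let $q>1$, and let $\theta_1,\dots,\theta_k\in(0,\pi)$ with $k\ge0$. There are a Riemannian disk with geodesic sides and corners of angles $\theta_1,\dots,\theta_k$, in this cyclic order, and a positive smooth function $h$ on it, such that $\Ric^h>0$.

We may assume that the curvature is constant near each corner. We may also assume that near each side the metric is $dy^2+J(x,y)^2dx^2$, where $y$ is the distance to the side and $J$ is smooth and even in $y$.
\end{lemma}

\begin{proof}
If $k=0$, take a hemisphere and $h=1$. Otherwise choose $b<1$ with $qb>1$. For small $a>0$, the first two inequalities of \eqref{exponents} hold with $d=1$. By \eqref{eigen}, the metric $d\tau^2+\tau^{-2a}dz^2$ on $\{\tau>0\}$ then has $\Ric^h>0$ for $h=\tau^b$.

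Consider a geodesic tangent to the line $\tau=1$. In both directions it moves toward $\tau=0$. By Clairaut's relation, its angle $\vartheta$ with the lines $\tau=\mathrm{const}$ satisfies $\cos\vartheta=\tau^a$, so $\vartheta$ increases from $0$ to $\pi/2$. Let $z_j$ be the displacement in $z$ at which $\vartheta=(\pi-\theta_j)/2$. Two such geodesics whose points of tangency are $2z_j$ apart meet at the interior angle $\theta_j$. Make $z$ periodic with period $2\sum z_j$. We obtain a closed geodesic polygon with the required angles. Keep the side of it on which $\tau$ is large.

For large $\tau_0$, the circle $\tau=\tau_0$ has positive total geodesic curvature less than $2\pi$. Replace $\{\tau>\tau_0\}$ by the spherical cap with the same boundary length and geodesic curvature. Extend $h$ over the cap as a radial $C^1$ function that is concave and nonincreasing in the distance from the center, and constant near the center. Then $\Ric^h>0$ on the cap. Mollify the radial functions near $\tau_0$, as in Lemma \ref{neck}.

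The last assertions require only $C^2$-small changes. In normal coordinates at a corner, the metric agrees to second order with one of constant curvature. We interpolate between the two in a small ball, which keeps radial lines geodesic. In Fermi coordinates along a side, $J$ agrees to second order in $y$ with $\cos(\sqrt{K(x)}\,y)$, where $K(x)$ is the curvature along the side. Near the corners the two now agree exactly. We interpolate between them in a thin strip.
\end{proof}

\subsection{Metric Construction}

\begin{proof}[Proof of Theorem \ref{C}]
By hypothesis $\fz=0$. If there are no singular orbits, then $M/G$ is a closed two-orbifold with trivial orbifold fundamental group. It is a sphere, a teardrop or a spindle, and so it has a metric of positive curvature. Lift this metric in each tube, patch the lifts, and apply Theorem \ref{lift} with $h=1$.

Now suppose that there are singular orbits. By \cite[Theorem IV.8.6]{Br}, there are no exceptional orbits, and $M/G$ is a disk whose boundary consists of the singular orbits. Representations of cohomogeneity two are polar. At finitely many boundary points the quotient of the slice is a Weyl chamber with two walls; these are the corners. At the other boundary points the slice is $\R\oplus\R^{l+1}$ with $l\ge1$, and the isotropy group is transitive on $S^l$. Since the principal orbits have positive dimension and finite fundamental group, $q\ge2$. Take the polygon of Lemma \ref{polygon} with the angles of these chambers. We must lift its metric to $M$.

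At a corner, give a small ball $B\subset V$ the rotationally symmetric metric of the prescribed constant curvature. Give $G\times_KB$ the quotient metric of $G\times B$. This tube is polar and has the right quotient.

The normal exponential map of $B$ along a wall gives a tubular neighborhood of the corresponding side stratum, near its end, of the form $I\times(G\times_{K'}D^{l+1})$. By the equivariant tubular neighborhood theorem, these extend to a tubular neighborhood of the whole side stratum. We parameterize the side by an interval $I$ of the prescribed length. We identify the fibers over $I$ by an invariant lift of $\partial_x$ that preserves the orthogonal bundle structure and agrees with the given lifts near the ends. If there are no corners, $I$ is a circle and this description is local.

On this neighborhood take the sum of $J(x,|y|)^2dx^2$ and a quotient metric of $G\times D^{l+1}$. It is smooth because $J$ is even. It has the right quotient, and its normal spaces to the orbits are spanned by $\partial_x$ and the radial direction. On the overlaps these are the normal spaces of the corner metrics.

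We have now identified a neighborhood of $\partial(M/G)$ with a neighborhood of the boundary of the polygon. Extend the identification over the interior disk, lift the metric there arbitrarily, and patch. The result is an invariant metric $g$ for which $S$ is covered by polar tubes. The function $h$ is piecewise smooth, and $\Ric^h$ has a positive lower bound. Theorem \ref{lift} completes the proof.
\end{proof}

\section{An Obstruction from Branched Covers}\label{obstruction}

A Ricci-positive space with cone angle less than $\pi$ along a set of codimension two remains Ricci-positive when that angle is doubled. Myers' theorem therefore restricts more than the orbifold fundamental group. We use the following weighted form of it.

\begin{theorem}\cite{Qi}\label{myers}
Suppose that $\Ric-q\Hess h/h\ge c>0$ along a minimizing geodesic in an $m$-manifold, where $h>0$ and $q\geq 0$. Then the geodesic has length at most $\pi\sqrt{(m+q-1)/c}$.
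\end{theorem}

The statement in \cite{Qi} concerns complete manifolds, but it is proved by the second variation formula along a single geodesic.

\subsection{Connected Sums of Orbifolds}

\begin{proof}[Proof of Theorem \ref{D}(ii)]
Let $S^2(3,5)$ be the spindle with cone points of orders $3$ and $5$. It has a metric of positive curvature, and its orbifold fundamental group is trivial. The same is true of $\mathcal O=S^2(3,5)\times S^{n-2}$ with positive Ricci curvature in place of positive curvature.

Let $D$ be the singular set of $\mathcal O\#\mathcal O$, where the sum is taken at smooth points. The complement of $D$ has fundamental group $\Z*\Z$, and each meridian is conjugate to a free generator or its inverse. The surjection onto $\Z/2*\Z/2$ therefore defines an infinite cover $X\to\mathcal O\#\mathcal O$, branched with degree two along $D$.

Suppose that $\mathcal O\#\mathcal O$ has a Ricci-positive metric. The lifted length metric on $X$ is complete, locally compact and unbounded. At a point over $D$, the tangent cone is $\R^{n-2}\times C$, where $C$ is a two-dimensional cone of angle $4\pi/3$ or $4\pi/5$. Both angles are less than $2\pi$. So every line through the axis of this cone lies in the axis.

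A minimizing geodesic that starts at a regular point and reaches the singular set arrives transversally, because that set is totally geodesic in an orbifold chart. If it continued to minimize, rescaling would produce a line through the axis and not contained in it. Hence minimizing geodesics between regular points of $X$ stay in the regular part. By Theorem \ref{myers} with $h=1$, the space $X$ is bounded. This is a contradiction.
\end{proof}

\subsection{Actions of Cohomogeneity Three}

We use the following result of Fintushel and Pao \cite{Fi,Pa}. Let $D\subset S^3$ be a knot, divided into two arcs, and let $m_1,m_2\ge2$ be coprime. Then there is a smooth circle action on $S^4$ with orbit space $S^3$ whose isotropy groups are as follows. They are $\Z/m_1$ and $\Z/m_2$ over the two open arcs, the whole circle over the two endpoints, and trivial elsewhere.

\begin{proof}[Proof of Theorem \ref{D}(i)]
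Take $(m_1,m_2)=(3,5)$, and let $D$ be the connected sum of two trefoils. The double cover of $S^3$ branched along $D$ is a connected sum of two lens spaces with fundamental groups $\Z/3$. So its universal cover $X$ is noncompact.

Let $M$ be either $S^4$ with this circle action, or $SU(2)\times_{S^1}S^4$ with the induced action of $SU(2)$. The latter is an $S^4$-bundle over $S^2$, and hence simply connected. The two actions have the same orbit space and the same slice representations.

Suppose that $M$ has an invariant metric with $\Ric\ge c>0$. Let $q$ be the dimension of a principal orbit, and let $h^q$ be its volume. By \cite[Theorem 2]{Lo}, the quotient metric on $S^3\setminus D$ satisfies $\Ric-q\Hess h/h\ge c$. Lift the quotient metric and $h$ to $X$.

Over the open arcs, the cone angles of $X$ are $4\pi/3$ and $4\pi/5$. As in the previous proof, a minimizing geodesic that starts at a regular point cannot cross the singular set there.

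Over an endpoint, the tangent cone of $X$ is the cone over the double cover of $S^3/S^1$ branched at its two singular points. Here the circle acts on $S^3$ with weights $3$ and $\pm5$. The distances from any point of this double cover to the two branch points add up to $\pi/2$. So the double cover has diameter $\pi/2$, and no minimizing geodesic passes through the vertex.

Thus minimizing geodesics between regular points of $X$ stay in the regular part. By Theorem \ref{myers}, $X$ is bounded. This is impossible, since $X$ is complete, locally compact and noncompact.
\end{proof}

\end{document}
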